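\documentclass[11pt,a4paper]{amsart}
\usepackage[english]{babel}
\usepackage{amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\smin}{\sigma_{\min}}

\begin{document}

\title[Global product structure and conformal distortion]{Global product structure for Anosov diffeomorphisms with slowly growing conformal distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a $C^1$ Anosov diffeomorphism has global product structure, and is topologically conjugate to an infra-nilmanifold automorphism, if the product of the exponential growth rates of its stable and unstable quasiconformal distortions is at most $1/40$ of the product of its weakest rates of contraction and expansion. Transitivity is not assumed and the dimensions are arbitrary. As applications, we classify up to topological conjugacy the Anosov diffeomorphisms whose unstable distortion grows subexponentially, and we remove transitivity from the rigidity theorem of Kalinin--Sadovskaya and Zhang.
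\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold. A $C^1$ diffeomorphism $f$ of $M$ is \textit{Anosov} if $TM$ is the sum of two invariant subbundles $E^s$ and $E^u$, the first uniformly contracted and the second uniformly expanded by an iterate of $Df$. Conjecturally, every such map is topologically conjugate to a hyperbolic affine automorphism of an infra-nilmanifold. Two consequences of this conjecture are themselves open. One is that $f$ is transitive. The other is that $f$ has \textit{global product structure}: in the universal cover, each stable leaf meets each unstable leaf exactly once.

The conjecture is known in codimension one \cite{fra70,new70} and under pinching of the spectrum. To describe the second case, write $\smin(A)=\|A^{-1}\|^{-1}$ and
\[
\chi_u=\lim_{n\to\infty}\frac1n\log\min_{x}\smin(Df^n|_{E^u_x}),\qquad
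\bar\chi_u=\lim_{n\to\infty}\frac1n\log\max_{x}\|Df^n|_{E^u_x}\|.
\]
Throughout the paper, a quantity with index $s$ is the corresponding quantity with index $u$ for $f^{-1}$. The results of Brin \cite{bri77} and Brin--Manning \cite{bm81}, as sharpened by Nekrashevych \cite{nek20}, prove the conjecture when
\begin{equation}\label{brin}
(\bar\chi_s-\chi_s)(\bar\chi_u-\chi_u)<\chi_s\chi_u .
\end{equation}
(Nekrashevych works with Smale spaces, and \eqref{brin} is the spectral form of his hypothesis.)

Condition \eqref{brin} compares the expansion along one orbit with the expansion along another. The \textit{quasiconformal distortion} and its growth rate,
\[
K^u(n,x)=\frac{\|Df^n|_{E^u_x}\|}{\smin(Df^n|_{E^u_x})},\qquad
\kappa_u=\lim_{n\to\infty}\frac1n\log\max_x K^u(n,x),
\]
only compare vectors at the same point. Clearly $0\le\kappa_u\le\bar\chi_u-\chi_u$. One calls $f$ \textit{uniformly $u$-quasiconformal} if $\dim E^u\ge2$ and $K^u$ is bounded. For these maps the following is known.

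\begin{theorem}[Kalinin--Sadovskaya \cite{ks03}, Zhang \cite{zha23}]\label{known}
Suppose that the Anosov diffeomorphism $f$ is $C^\infty$, transitive and uniformly $u$-quasiconformal. Then its stable holonomies are defined on entire unstable leaves, and $f$ has global product structure. If $f$ is also uniformly $s$-quasiconformal, then it is $C^\infty$-conjugate to an affine automorphism of a finite factor of a torus.
\end{theorem}

Distributions of dimension at least three are treated in \cite{ks03}, and two-dimensional ones in \cite{zha23}. Both papers follow Ghys \cite{ghy95} in showing that the holonomies are M\"obius maps, and both need the continuous invariant conformal structure of \cite{sad05}. Recently Zhang \cite{zha26} removed transitivity, and obtained a biholomorphic classification, in the special case of holomorphic Anosov diffeomorphisms of complex codimension one.

In this paper we drop both transitivity and smoothness, and we allow the distortion to grow exponentially. Up to a universal constant, the spectral widths in \eqref{brin} can be replaced by $\kappa_s$ and $\kappa_u$.

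\begin{theorem}\label{main}
Let $f$ be a $C^1$ Anosov diffeomorphism of a closed connected manifold. If
\begin{equation}\label{cond}
40\,\kappa_s\kappa_u\le\chi_s\chi_u,
\end{equation}
then $f$ is transitive, its stable and unstable holonomies are homeomorphisms between entire leaves, and $f$ has global product structure. Moreover, $f$ is topologically conjugate to a hyperbolic affine automorphism of an infra-nilmanifold.
\end{theorem}

This follows from a more precise statement, which also covers \eqref{brin}. Set
\begin{gather*}
p_u=\frac{\bar\chi_u-\chi_u}{\chi_u},\qquad
q_u=4\Big(1-\frac1{\dim E^u}\Big)\frac{\kappa_u}{\chi_u},\\
\theta_u=\min\{p_u,q_u\},\qquad
\hat\theta_u=\min\{p_u,\,2q_u+q_u^2/2\}\ge\theta_u .
\end{gather*}

\begin{theorem}\label{precise}
Let $f$ be a $C^1$ Anosov diffeomorphism of a closed connected manifold.
\begin{enumerate}[\rm(1)]
\item If $\theta_u\hat\theta_s<1$ or $\hat\theta_u\theta_s<1$, then $f$ is transitive.
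\item If $f$ is transitive and $\theta_u\theta_s<1$, then all the conclusions of Theorem \ref{main} hold.
\end{enumerate}
\end{theorem}

\begin{remark}
Strict inequality in \eqref{cond} is a $C^1$-open condition, and it allows arbitrarily wide spectra. For an example, take the product of two copies of the cat map on $\mathbb T^4$. In coordinates $v=(v_u,v_s)$ near the origin, precompose it with $v\mapsto(e^{\psi}v_u,e^{-\psi}v_s)$. Here $\psi=\psi(\log|v|)\ge0$ vanishes outside a small ball, equals $t$ near the origin, and satisfies $|\psi'|\le\varepsilon$. For small $\varepsilon$ the cone criterion shows that the new map is Anosov, with $\kappa_s,\kappa_u=O(\varepsilon)$ and with $\chi_s,\chi_u$ changed by $O(\varepsilon)$, uniformly in $t$. On the other hand $\bar\chi_s,\bar\chi_u\ge t$.
\end{remark}

\begin{remark}
We do not claim that the constant $40$ is optimal. For transitive maps Theorem \ref{precise} lowers it to $16$. We have not been able to lower it to $1$, nor to remove the hypothesis on distortion altogether, even when $\dim E^u=2$.
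\end{remark}

If $\kappa_u=0$, then \eqref{cond} imposes nothing on $E^s$, and the algebraic model can be identified.

\begin{corollary}\label{flat}
A $C^1$ Anosov diffeomorphism $f$ with $\kappa_u=0$ is topologically conjugate to a hyperbolic affine automorphism of a finite factor of a torus, all of whose unstable eigenvalues have the same modulus. This applies if $f$ is uniformly $u$-quasiconformal. It also applies if $f$ is $C^{1+\text{H\"older}}$ and, whenever $f^nx=x$, the eigenvalues of $Df^n|_{E^u_x}$ have a common modulus, which may depend on $x$.
\end{corollary}

Conversely, each of these automorphisms has $\kappa_u=0$. Since Theorem \ref{main} supplies the transitivity required in Theorem \ref{known}, we also obtain:

\begin{corollary}
Every $C^\infty$ Anosov diffeomorphism of a closed connected manifold which is uniformly $u$- and $s$-quasiconformal is $C^\infty$-conjugate to an affine automorphism of a finite factor of a torus.
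\end{corollary}

The outline of the proof is Brin's, in the symmetric form of \cite{nek20}. One bounds the unstable size of a rectangle by a power of its stable size and conversely, and the two bounds close up if the product of the exponents is less than one. The new ingredient is a bound whose exponent involves $\kappa_u$ instead of $\bar\chi_u-\chi_u$. Stable holonomy preserves the Margulis measure, so the image of a small disc is thin. A long thin set has large conformal capacity, so it can only be produced by a map of large distortion. No invariant conformal structure is needed. The use of the Margulis measure to control holonomies is familiar in codimension one, see Hiraide \cite{hir01}, and our analytic tools are classical ones from the theory of Sobolev spaces and quasiconformal maps.

\medskip

\noindent\textbf{Organization of this paper. }Section 2 contains the facts about rectangles and Margulis measures that we need. In Section 3 we estimate the holonomy images of discs. Theorems \ref{main} and \ref{precise} are proved in Section 4, and Corollary \ref{flat} in Section 5.

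\section{Some dynamical preliminaries}

Let $d$ be the distance in $M$, and let $d^u,d^s$ be the distances along the leaves, taken to be infinite between different leaves. Closed leafwise balls are denoted $B^u(x,r)$ and $B^s(x,r)$. Diameters and topological notions for subsets of a leaf refer to the leafwise distance. We use a smooth adapted metric, so that for some $0<\lambda<1<\Lambda$,
\begin{equation}\label{adapted}
\lambda^{-1}d^u(x,y)\le d^u(fx,fy)\le\Lambda\, d^u(x,y),
\end{equation}
and likewise for $d^s$ and $f^{-1}$.

Put $k=\dim E^u$. After multiplying the metric by a large constant, we have for each $x$ a $C^1$ chart $\varphi_x:\{\xi\in\R^k:|\xi|<10\}\to W^u(x)$ which sends $0$ to $x$ and is $2$-bi-Lipschitz. The \textit{disc} with centre $x$ and radius $r\le1$ is $\varphi_x(\{|\xi|\le r\})$. It contains $B^u(x,r/2)$ and is contained in $B^u(x,2r)$.

Fix $0<\delta<1/8$ so small that the local product $[x,y]=W^s_{\rm loc}(x)\cap W^u_{\rm loc}(y)$ is defined and continuous for $d(x,y)\le4\delta$, with $d^s(x,[x,y])\le1$ and $d^u(y,[x,y])\le1$. These two distances tend to zero uniformly with $d(x,y)$. We will also use that, for each $T$,
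\begin{equation}\label{leaftop}
d^u(x,y)\to0\quad\text{uniformly as }d(x,y)\to0\text{ subject to }d^u(x,y)\le T,
\end{equation}
and likewise for $d^s$. Indeed, a fixed backward iterate puts $x$ and $y$ in one local unstable manifold.

The letter $C$ denotes constants which may change from line to line. They depend on $f$ and on the data fixed in each statement, but never on the rectangle under consideration.

\begin{lemma}\label{unique}
Let $g,g'$ be continuous maps from a connected space to $M$ such that $d^s(g,g')$ and $d^u(g,g')$ are bounded. If $g$ and $g'$ agree at one point, then $g=g'$.
\end{lemma}

\begin{proof}
The coincidence set is closed. Near any of its points both leafwise distances are small by \eqref{leaftop}, so $g=[g,g']=g'$ there. Hence it is also open.
\end{proof}

Let $X\subset W^u(x)$ and $Y\subset W^s(x)$ be continua containing $x$. A \textit{rectangle} on $(X,Y)$ is a continuous map $R:X\times Y\to M$ such that $R(a,x)=a$, $R(x,b)=b$, and the numbers
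\[
U(R)=\sup_{b\in Y}\diam^u R(X,b),\qquad S(R)=\sup_{a\in X}\diam^s R(a,Y)
\]
are finite. Thus $R(a,b)\in W^s(a)\cap W^u(b)$. By Lemma \ref{unique} there is at most one rectangle on $(X,Y)$. We write $h_b=R(\cdot,b)$; by \eqref{leaftop} this is a continuous map into the leaf $W^u(b)$. Conjugating $R$ by $f^j$ gives a rectangle $f^jR$ on $(f^jX,f^jY)$. For $E\subset W^u(x)$ and $N\ge0$, let
\[
E^{(N)}=\{a\in W^u(x): d^u(f^Na,f^NE)<\delta\}.
\]

\begin{lemma}\label{extend}
If $S(f^NR)\le\delta$, then $R$ extends to a map on $X^{(N)}\times Y$ which still has the defining properties of a rectangle. The extended maps $h_b$ are injective, and
\begin{equation}\label{local}
f^Nh_b(a')=[f^Na',f^Nh_b(a)]\qquad\text{if }a\in X,\ d^u(f^Na,f^Na')<\delta .
\end{equation}
\end{lemma}

\begin{proof}
We may assume $N=0$. For $a,a'$ as in \eqref{local}, the map $b\mapsto[a',R(a,b)]$ is continuous on $Y$ and sends $x$ to $a'$. Its value is at bounded stable distance from $a'$ and at bounded unstable distance from $b$. By Lemma \ref{unique} this map does not depend on $a$, and it equals $R(a',\cdot)$ if $a'\in X$. This defines the extension. If $h_b(a')=h_b(a'')$, then $R(a',\cdot)=R(a'',\cdot)$ by the same lemma, and evaluation at $x$ gives $a'=a''$.
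\end{proof}

The maps $h_b$ need not be differentiable. The next lemma provides a substitute.

\begin{lemma}\label{smooth}
There is $0<\delta_1\le\delta$ with the following property. Suppose that $S(R)\le\delta_1$, that $b\in Y$, and that $\Omega\subset X$ is open in $W^u(x)$. Then there is a $C^1$ embedding $g:\Omega\to W^u(b)$ such that
\[
\|Dg\|\le2,\qquad \smin(Dg)\ge\tfrac12,\qquad d^u(g,h_b)\le1,\qquad g(\Omega)\subset h_b(\Omega^{(0)}).
\]
\end{lemma}

\begin{proof}
Choose a smooth subbundle $F$ complementary to $E^u$, and let $\Delta(z)$ be the image under $\exp_z$ of a ball of small fixed radius in $F_z$. Local unstable manifolds vary continuously in the $C^1$ topology. So transversality and compactness give $\rho>0$ such that the following holds when $d(a,c)$ is small enough. For $z\in B^u(a,\rho)$, the set $\Delta(z)\cap B^u(c,4\rho)$ is a single point $\pi_{a,c}(z)$, and $\pi_{a,c}$ is a $C^1$ embedding which tends to the inclusion in the $C^1$ topology, uniformly as $d(a,c)\to0$.

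Write $h=h_b$ and put $g(a)=\pi_{a,h(a)}(a)$ and $a^*=[g(a),a]$. The distances $d^u(g(a),h(a))$ and $d^u(a^*,a)$ tend to zero uniformly with $\delta_1$. Hence, for small $\delta_1$, uniqueness of the intersection point gives
\begin{equation}\label{pi}
g(a')=\pi_{a,h(a)}(a')\qquad\text{if }d^u(a,a')<\rho\text{ and }d^u(h(a),h(a'))<\rho .
\end{equation}
So $g$ is $C^1$ and satisfies the bounds on the derivative. By \eqref{local} we have $h(a^*)=[a^*,h(a)]=g(a)$, which proves the inclusion. Finally, if $g(a)=g(a')$, then $a^*=(a')^*$ because $h$ is injective. Then \eqref{pi} applies to the pair $a,a'$ and gives $a=a'$.
\end{proof}

We fix $\delta_1$ which works for both $f$ and $f^{-1}$, and measure the size of a rectangle by
\[
n_s(R)=\min\{n\ge0:S(f^nR)\le\delta_1\},\qquad
n_u(R)=\min\{n\ge0:U(f^{-n}R)\le\delta_1\}.
\]
By \eqref{adapted}, for every $n\ge0$,
\begin{equation}\label{level}
n_u(R)\le n+C\log\big(2+U(f^{-n}R)\big).
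\end{equation}
Replacing $f$ by $f^{-1}$ exchanges $X$ with $Y$ and $n_u$ with $n_s$.

\medskip

We turn to measures. The following facts about the spectral decomposition are standard \cite{bow75}. Each attractor $A_i$ of $f$ is a union of unstable leaves. Its basin is open and is the union of the stable leaves meeting $A_i$. The union $O$ of all the basins is dense. Thus $Z=M\setminus O$ is a closed invariant union of stable leaves. Since $M$ is compact and connected, $Z$ is empty if and only if $f$ is transitive.

By Ruelle--Sullivan \cite{rs75}, the unstable leaves in $A_i$ carry locally finite measures of full support, the Margulis measures, which are invariant under local stable holonomies and satisfy $\mu(fE)=\beta_i\,\mu(E)$. Here $\log\beta_i>0$ is the entropy of $f|_{A_i}$. Every germ of stable holonomy becomes a local one after iteration, so it preserves these measures. We can therefore transport them along the stable leaves to the whole basin. This gives, for every unstable leaf $L$, a locally finite measure $\mu$ of full support on $L\cap O$, with the same invariance and scaling properties. In particular, in the setting of Lemma \ref{extend},
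\begin{equation}\label{inv}
\mu\big(f^{-m}h_b(E)\big)\le\mu(E)\qquad\text{for all Borel }E\subset X^{(N)}\cap O\text{ and }m\ge0 .
\end{equation}

\begin{lemma}\label{measure}
There are $\alpha,c_0>0$ and a compact set $Q_0\subset O$ such that:
\begin{enumerate}[\rm(1)]
\item for each compact $Q\subset O$ there is $C$ with $\mu(Q\cap B^u(y,r))\le Cr^\alpha$ for all $y\in M$ and $0<r\le1$;
\item $\mu(Q_0\cap B^u(y,1))\ge2c_0$ for all $y\in M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The closure $Q'$ of $\bigcup_{n\ge0}f^nQ$ is a compact subset of $O$. Cover it by the interiors of finitely many compact product boxes in $O$. All unstable plaques of one box have the same finite measure, so there is $\rho>0$ with $\mu(B^u(z,\rho))\le C$ for $z\in Q'$. Hence $\mu(B^u(z,\rho\Lambda^{-n}))\le C(\min_i\beta_i)^{-n}$ for $z\in Q$. This gives (1) with $\alpha=\log(\min_i\beta_i)/\log\Lambda$.

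(2) Let $y\in M$. As $O$ is open, dense and a union of stable leaves, there are small discs $B\subset O\cap W^u_{\rm loc}(y)$ arbitrarily close to $y$. For $y'$ in a small compact neighbourhood $V$ of $y$, the set $[B,y']$ lies in $B^u(y',1)$, has measure $\mu(B)>0$, and is contained in the compact set $[B,V]\subset O$. Finitely many such neighbourhoods cover $M$.
\end{proof}

\section{Conformal energy}

The conformal energy of a function $v$ on an unstable leaf is $\int|\nabla v|^k$, where $k=\dim E^u$. Unless another measure is indicated, integrals are taken with respect to volume, and $v_D$ denotes the mean of $v$ on $D$. Our first lemma is a Poincar\'e inequality of a classical type, compare \cite{maz11}.

\begin{lemma}\label{poincare}
Let $v$ be a compactly supported $C^1$ function on an unstable leaf $L$. If $\mu(Q_0\cap\{v\ne0\})\le c_0$, then
\[
\int_L|v|^k\le C\int_L|\nabla v|^k,
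\]
with $C$ independent of $L$ and $v$.
\end{lemma}

\begin{proof}
Fix $y\in L$ and work in the chart $\varphi_y$, in which $D=\{|\xi|<3\}$ contains $B^u(y,1)$. Let $\nu$ be the restriction of $\mu$ to $Q_0\cap B^u(y,1)\cap\{v=0\}$. By Lemma \ref{measure} its mass lies between $c_0$ and $C$, and the function $F_r(\xi)=\nu\{\zeta:|\zeta-\xi|\le r\}$ is bounded by $Cr^\alpha$.

We claim that $I(\xi)=\int|\xi-\zeta|^{1-k}\,d\nu(\zeta)$ has uniformly bounded norm in $L^{k'}(D)$, where $1/k+1/k'=1$. This is obvious if $k=1$. If $k\ge2$, Fubini's theorem gives $\|F_r\|_1\le Cr^k$, so
\[
\|F_r\|_{k'}\le\|F_r\|_\infty^{1/k}\,\|F_r\|_1^{1/k'}\le Cr^{\alpha/k+k-1}.
\]
The claim follows because $I\le C\sum_{j\ge-3}2^{j(k-1)}F_{2^{-j}}$ on $D$.

Since $v$ is $C^1$, the inequality $|v(\zeta)-v_D|\le C\int_D|\xi-\zeta|^{1-k}|\nabla v(\xi)|\,d\xi$ holds at every $\zeta\in D$, see \cite[Lemma 7.16]{gt01}. Integrating it against $\nu$ and using the claim, we get $|v_D|\le C\|\nabla v\|_{L^k(D)}$. The usual Poincar\'e inequality now gives $\int_D|v|^k\le C\int_D|\nabla v|^k$. Sum over the points $y$ of a maximal $1$-separated subset of $L$. The sets $\varphi_y(D)$ cover $L$ with bounded multiplicity, and the lemma follows.
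\end{proof}

The next lemma is the main estimate of the paper.

\begin{lemma}\label{core}
For every $\theta>q_u$ there is $C$ with the following property. Let $R$ be a rectangle on $(X,Y)$, let $B\subset X$ be a disc, and let $b\in Y$, $N\ge n_s(R)$ and $m\ge0$. Suppose that
\begin{equation}\label{thin}
\mu\big(Q_0\cap f^{-m}h_b(B^{(N)})\big)\le c_0 .
\end{equation}
Then $\diam f^{-m-n}h_b(B)\le C$ for all integers $n\ge\theta(N+m/2)$.
\end{lemma}

\begin{proof}
Choose $\kappa>\kappa_u$ and $0<\chi<\chi_u$ with $4(1-1/k)\kappa<\theta\chi$. Write $B=\varphi_y(\overline{D_*})$, where $D_*\subset\R^k$ is an open ball centred at $0$. Apply Lemma \ref{smooth} to the rectangle $f^NR$, the point $f^Nb$ and the set $\Omega=f^N\varphi_y(D_*)$, and put
\[
G=f^{-N-m}\circ g\circ f^N\circ\varphi_y .
\]
This is a $C^1$ embedding of $D_*$ into $f^{-m}h_b(B^{(N)})$, within distance $1$ of $f^{-m}\circ h_b\circ\varphi_y$. It satisfies
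\begin{equation}\label{distortion}
\|DG\|\le4\Lambda^N,\qquad \frac{\|DG\|}{\smin(DG)}\le H:=Ce^{\kappa(2N+m)} .
\end{equation}

We first bound the energy of $G$ on a ball $D$ whose concentric double $2D$ lies in $D_*$. Take a smooth function $\eta$, compactly supported in $2D$ and equal to $1$ on $D$, with $\int|\nabla\eta|^k\le C$. By scale invariance, $C$ does not depend on $D$. Extend $v=\eta\circ G^{-1}$ by zero to the whole leaf. By \eqref{thin}, Lemma \ref{poincare} applies to $v$, and so
\[
\vol G(D)\le\int|v|^k\le C\int|\nabla v|^k
\le C\int_{2D}|\nabla\eta|^k\,\frac{|\det DG|}{\smin(DG)^k}\le CH^{k-1}.
\]
Since $\|DG\|^k\le H^{k-1}|\det DG|$ and $G$ is injective, it follows that
\begin{equation}\label{energy}
\int_D\|DG\|^k\le CH^{2k-2}.
\end{equation}

Next we pass from energy to distance. The function $w(\xi)=d^u(G(0),G(\xi))$ is Lipschitz on $D_*$, with $|\nabla w|\le\|DG\|$. Given $\xi\in D_*$, let $D_j$ be the image of $D_0=\frac12D_*$ under the homothety with centre $\xi$ and ratio $(9/10)^j$. By convexity $2D_j\subset D_*$. Also $D_j\cap D_{j+1}$ contains a ball whose radius is half that of $D_j$. The Poincar\'e inequality, \eqref{distortion} and \eqref{energy} give
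\[
|w_{D_j}-w_{D_{j+1}}|\le C\|\nabla w\|_{L^k(D_j\cup D_{j+1})}
\le C\min\big\{H^{2-2/k},\ \Lambda^N(9/10)^j\big\}.
\]
Summing over $j$, we get $|w(\xi)-w_{D_0}|\le C(N+1)H^{2-2/k}$. This holds for every $\xi\in D_*$, and $w(0)=0$. Since $h_b$ is continuous on the closed disc $B$, we conclude that
\[
\diam f^{-m}h_b(B)\le C(N+1)\,e^{4(1-1/k)\kappa(N+m/2)}\le Ce^{\theta\chi(N+m/2)} .
\]
Finally, $f^{-n}$ multiplies unstable distances by at most $Ce^{-\chi n}$.
\end{proof}

For small discs in a compact part of $O$, hypothesis \eqref{thin} follows from the invariance of $\mu$.

\begin{proposition}\label{discO}
Let $\theta>\theta_u$ and let $Q\subset O$ be compact. There are $r=r(Q)\in(0,1/16]$ and $C$ with the following property. Let $R$ be a rectangle on $(X,Y)$, let $B\subset Q$ be a disc of radius at most $r$, and suppose that $f^{-j}B\subset X$ for some $j\ge0$. Then
\begin{equation}\label{disc}
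\diam f^{-n}h_b(f^{-j}B)\le C\lambda^j\qquad\text{for all }b\in Y\text{ and }n\ge\theta\,n_s(R).
\end{equation}
If $\theta>p_u$, the assumption $B\subset Q$ can be omitted.
\end{proposition}

\begin{proof}
Since $n_s(f^jR)\le n_s(R)$, the general case follows from the case $j=0$ applied to $f^jR$. So let $j=0$.

If $\theta>p_u$, we use Brin's argument. Choose $\bar\chi>\bar\chi_u$ and $\chi<\chi_u$ with $\bar\chi<(1+\theta)\chi$, and let $N=n_s(R)$. Any two points of $f^NB$ are joined in $f^NB$ by a path of length at most $Ce^{\bar\chi N}$. Cut this path into pieces shorter than $\delta$. By \eqref{local} we get $\diam f^Nh_b(B)\le Ce^{\bar\chi N}$, and so $\diam f^{-n}h_b(B)\le Ce^{\bar\chi N-\chi(N+n)}\le C$.

If $\theta>q_u$, let $Q^*\subset O$ be a compact neighbourhood of $Q$. By Lemma \ref{measure}(1) we can choose $r$ and $N_0$, depending only on $Q$, so that $B^{(N)}\subset Q^*$ and $\mu(B^{(N)})\le c_0$ for all $N\ge N_0$. By \eqref{inv}, Lemma \ref{core} applies with $m=0$ and $N=n_s(R)+N_0$. This proves \eqref{disc}, because changing $n$ by a bounded amount changes diameters by a bounded factor.
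\end{proof}

When $f$ is transitive we can take $Q=M$. The rest of this section is needed only for the proof of transitivity.

Let $\varrho(z)=d^u(z,Z)\in[0,\infty]$. Then $\varrho\ge d(\cdot,Z)$ and $\lambda^{-1}\varrho\le\varrho\circ f\le\Lambda\varrho$. If $z$ is close to a point $z'\in Z$, then $[z',z]\in Z$, so $\varrho(z)$ is small. Therefore the closure $Q_1$ of $\{\varrho\ge1/2\}$ in $M$ is a compact subset of $O$.

\begin{lemma}\label{path}
Suppose $0<\varrho(z)\le1$. Then there are $j_0\ge0$ and unstable paths $\gamma_j$, $j\ge j_0$, of length at most $\Lambda$ and contained in $\{\varrho\ge1\}$, such that the paths $f^{-j}\gamma_j$ concatenate to a path which starts at $z$ and converges in $W^u(z)$ to a point $z_\infty\in Z$.
\end{lemma}

\begin{proof}
Let $j_0\ge0$ be minimal with $\varrho(f^{j_0}z)\ge1$, and put $z_{j_0}=z$. Suppose that $1\le\varrho(f^jz_j)\le\Lambda$, as is the case for $j=j_0$. Follow a shortest unstable path from $f^jz_j$ to $Z$ until $\varrho=1$. Call this initial part $\gamma_j$, and call its endpoint $f^jz_{j+1}$. Then $1\le\varrho(f^{j+1}z_{j+1})\le\Lambda$, and the construction continues. The path $f^{-j}\gamma_j$ has length at most $\Lambda\lambda^j$, and $\varrho(z_j)\to0$.
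\end{proof}

Discs of radius at most $1/16$ centred on $\gamma_j$ lie in $Q_1$, so Proposition \ref{discO} applies to them. We use this to treat discs near $Z$, at the cost of a larger exponent and some extra room in $X$. Put $T=1+\Lambda/(1-\lambda)$.

\begin{proposition}\label{discM}
Let $\theta>\hat\theta_u$. There is $C$ such that \eqref{disc} holds for every rectangle $R$ on $(X,Y)$, every $j\ge0$, and every disc $B$ of radius at most $r(Q_1)$ whose centre $y$ satisfies $f^{-j}B^u(y,T)\subset X$.
\end{proposition}

\begin{proof}
As before we may take $j=0$. By Proposition \ref{discO} we may assume that $\theta\le p_u$ and $B\not\subset Q_1$. Then $\theta=2t+t^2/2$ for some $t>q_u$. Let $N=n_s(R)$. We have $B\subset B^u(y,1/8)$ and $B^{(N)}\subset B^u(y,1/4)$, and $\varrho<1/2$ somewhere on $B$. Hence $\varrho<1$ on $B^{(N)}$.

We claim that, with $n=\lceil tN\rceil$,
\begin{equation}\label{nearZ}
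\varrho\big(f^{-n}h_b(z)\big)\le C\qquad\text{for all }z\in B^{(N)} .
\end{equation}
If $z\in Z$, then $h_b(z)\in Z$ and there is nothing to prove. Otherwise take the paths $\gamma_i$ of Lemma \ref{path}. Cover each $\gamma_i$ by a bounded number of discs of radius $r(Q_1)$ centred on it. The images of these discs under $f^{-i}$, and the point $z_\infty$, lie in $B^u(y,T)\subset X$. Proposition \ref{discO} gives
\[
d^u\big(f^{-n}h_b(z),f^{-n}h_b(z_\infty)\big)\le C\sum_{i\ge0}\lambda^i .
\]
Since $h_b(z_\infty)\in Z$, this proves \eqref{nearZ}.

The function $\varrho$ has a positive lower bound on $Q_0$. By \eqref{nearZ} there is therefore $m\le tN+C$ such that $f^{-m}h_b(B^{(N)})$ is disjoint from $Q_0$. So \eqref{thin} holds. Lemma \ref{core} gives $\diam f^{-n'}h_b(B)\le C$ for
\[
n'=m+\lceil t(N+m/2)\rceil\le(2t+t^2/2)N+C=\theta N+C,
\]
and \eqref{disc} follows.
\end{proof}

\begin{corollary}\label{tame}
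Let $\theta>\hat\theta_u$. Every compact subset of $W^u(x)$ is contained in a continuum $X\ni x$ for which there is a constant $C_X$ such that
\[
n_u(R)\le\theta\,n_s(R)+C_X
\]
for every $Y$ and every rectangle $R$ on $(X,Y)$.
\end{corollary}

\begin{proof}
Take $T'\ge\Lambda T$ so large that $B^u(x,T')$ contains the given set. Define $X_{-1}=\{x\}$ and
\[
X_j=\{z\in W^u(x):d^u(f^jz,f^jX_{j-1})\le T'\},\qquad j\ge0 .
\]
These continua increase, and $X_j$ lies within distance $T'\lambda^j$ of $X_{j-1}$. So the closure $X$ of their union is a continuum.

If $z\in X_j$, then $f^jz$ is joined to $f^jX_{j-1}$ by a path in $f^jX_j$ of length at most $T'$. Every point $y$ of this path satisfies $f^{-j}B^u(y,T)\subset X_{j+1}\subset X$. Cover the path by a bounded number of discs of radius $r(Q_1)$ centred on it, and apply Proposition \ref{discM} with $n=\lceil\theta n_s(R)\rceil$. We find that $f^{-n}h_b(X_j)$ lies within distance $C\lambda^j$ of $f^{-n}h_b(X_{j-1})$. Summing over $j$ gives $U(f^{-n}R)\le C$, and \eqref{level} finishes the proof.
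\end{proof}

\section{Proof of Theorems \ref{main} and \ref{precise}}

A \textit{chain} at $x$ is a finite union $X=f^{-j_1}B_1\cup\dots\cup f^{-j_l}B_l\subset W^u(x)$, where $j_i\ge0$ and $B_i$ is a disc with centre $y_i$, such that $f^{-j_1}y_1=x$ and each later point $f^{-j_i}y_i$ belongs to one of the preceding pieces. Its \textit{weight} is $\sum_i\lambda^{j_i}$. We call it a \textit{$Q$-chain} if all the $B_i$ lie in the compact set $Q\subset O$ and have radius at most $r(Q)$. If $X$ is a $Q$-chain of weight at most $W$ and $\theta>\theta_u$, then by \eqref{disc} and \eqref{level} every rectangle $R$ on $(X,Y)$ satisfies
\begin{equation}\label{chain}
n_u(R)\le\theta\,n_s(R)+C\log(2+W).
\end{equation}

\begin{lemma}\label{exist}
Let $Y\subset W^s(x)$ be a continuum containing $x$, and let $\tau>0$ satisfy $\theta_u\tau<1$. Assume that there is $C_Y$ such that $n_s(R)\le\tau\,n_u(R)+C_Y$ for every rectangle $R$ with second side $Y$. Then for every $Q$-chain $X$ at $x$ of weight at most $W$ there is a rectangle $R$ on $(X,Y)$. Moreover $n_s(R)\le N$, where $N$ depends only on $Q$, $W$, $\tau$ and $C_Y$.
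\end{lemma}

\begin{proof}
Let the discs of $X$ grow from their centres, one after another. This gives an increasing family $(X_t)_{0\le t\le1}$ of $Q$-chains of weight at most $W$, continuous in the Hausdorff distance, with $X_0=\{x\}$ and $X_1=X$. Choose $\theta>\theta_u$ with $\theta\tau<1$. If a rectangle $R$ on $(X_t,Y)$ exists, then \eqref{chain} and the assumption give
\[
(1-\theta\tau)\,n_s(R)\le C\tau\log(2+W)+C_Y .
\]
So $n_s(R)\le N$, with $N$ as in the statement and independent of $t$. By uniform continuity there is $\varepsilon>0$ such that $X_{t'}\subset X_t^{(N)}$ whenever $t\le t'\le t+\varepsilon$. A rectangle on $(X_0,Y)$ exists trivially, and finitely many applications of Lemma \ref{extend} extend it to $(X_1,Y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{precise}(1)]
By symmetry we may assume $\theta_u\hat\theta_s<1$. Choose $\tau>\hat\theta_s$ with $\theta_u\tau<1$, and suppose that $Z\ne\emptyset$. As $O$ is dense, there is $z\in O$ with $0<\varrho(z)\le1$. The leaf $W^s(z)$ contains a point $b$ of an attractor $A$. Corollary \ref{tame}, applied to $f^{-1}$, gives a continuum $Y\subset W^s(z)$ which contains $z$ and $b$ and satisfies the assumption of Lemma \ref{exist}.

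Let $\gamma_j$ and $z_\infty$ be given by Lemma \ref{path}. For each $J$, the union of the paths $f^{-j}\gamma_j$ with $j\le J$ is contained in a $Q_1$-chain $X_J$ at $z$ which uses a bounded number of discs for each $j$. The weights of these chains are bounded. So there are rectangles on all the pairs $(X_J,Y)$, with $n_s\le N$ for one $N$. For large $J$ we have $z_\infty\in X_J^{(N)}$, and Lemma \ref{extend} produces a point
\[
h_b(z_\infty)\in W^s(z_\infty)\cap W^u(b)\subset Z\cap A .
\]
But $Z\cap A$ is empty. Hence $Z=\emptyset$ and $f$ is transitive.
\end{proof}

For the next two propositions, assume that $f$ is transitive and $\theta_u\theta_s<1$. Fix $\theta>\theta_u$ and $\tau>\theta_s$ with $\theta\tau<1$. We can now take $Q=M$ for both $f$ and $f^{-1}$.

\begin{proposition}\label{gps}
The stable and unstable holonomies of $f$ are homeomorphisms between entire leaves, and $f$ has global product structure.
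\end{proposition}

\begin{proof}
Every ball in $W^u(x)$ is contained in an $M$-chain at $x$, and every ball in $W^s(x)$ is contained in an $M$-chain at $x$ for $f^{-1}$. By \eqref{chain} for $f^{-1}$, chains of the second kind satisfy the assumption of Lemma \ref{exist}. So there are rectangles on all pairs of balls centred at $x$. By uniqueness they combine to a continuous map
\[
\Pi_x:W^u(x)\times W^s(x)\to M .
\]
If $y=\Pi_x(a,b)$, then
\begin{equation}\label{rebase}
\Pi_x(a',b')=\Pi_y\big(\Pi_x(a',b),\Pi_x(a,b')\big)\qquad\text{for all }a',b'.
\end{equation}
Indeed, for fixed $a'$ the two sides agree at $b'=b$, and Lemma \ref{unique} applies on every ball of $W^s(x)$ containing $b$.

Taking $a=b'=x$ in \eqref{rebase} gives $\Pi_b(\cdot,x)\circ\Pi_x(\cdot,b)=\mathrm{id}$. The same holds with $x$ and $b$ exchanged. So the stable holonomy $\Pi_x(\cdot,b):W^u(x)\to W^u(b)$ is a homeomorphism. By symmetry, so is the unstable holonomy $\Pi_x(a,\cdot):W^s(x)\to W^s(a)$.

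On $B^u(y,\delta)\times B^s(y,\delta)$ the map $\Pi_y$ is the local product, so it is a homeomorphism onto a set containing a ball of uniform radius $\varepsilon$ about $y$. By \eqref{rebase}, $\Pi_x$ is a local homeomorphism, and each point $(a,b)$ lies on a continuous section of $\Pi_x$ over the $\varepsilon$-ball about its image. Hence $\Pi_x$ is a covering. Its domain is homeomorphic to a Euclidean space, so it is the universal covering. The lifted leaves are the slices $W^u(x)\times\{b\}$ and $\{a\}\times W^s(x)$, and two such slices meet exactly once.
\end{proof}

To obtain the conjugacy we use the following criterion. It rests on Gromov's theorem on groups of polynomial growth and on \cite{bm81}.

\begin{theorem}[Hammerlindl {\cite[Theorem 1.1]{ham14}}]\label{ham}
Suppose that an Anosov diffeomorphism has global product structure, and that there is a polynomial $P$ such that
\[
d^u(\tilde x,\tilde z)+d^s(\tilde y,\tilde z)<P\big(d(\tilde x,\tilde y)\big),\qquad\text{where }\{\tilde z\}=\widetilde W^u(\tilde x)\cap\widetilde W^s(\tilde y),
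\]
for all $\tilde x,\tilde y$ in the universal cover. Then it is topologically conjugate to an infra-nilmanifold automorphism.
\end{theorem}

\begin{proposition}\label{poly}
The map $f$ satisfies the hypothesis of Theorem \ref{ham}.
\end{proposition}

\begin{proof}
Identify the universal cover with $W^u(x)\times W^s(x)$ in such a way that $\tilde x=(x,x)$. Join $\tilde x$ to $\tilde y$ by a path of length at most $\ell=d(\tilde x,\tilde y)+2$. Fix a small radius $r$ which is allowed in Proposition \ref{discO} for both $f$ and $f^{-1}$. For a point $(a_i,b_i)$ of the path, let $X_i\subset W^u(x)$ and $Y_i\subset W^s(x)$ be the sets for which $\Pi_x(X_i,b_i)$ and $\Pi_x(a_i,Y_i)$ are the unstable and stable discs of radius $r$ centred at $y_i=\Pi_x(a_i,b_i)$. The set $X_i\times Y_i$ contains a ball of uniform radius about $(a_i,b_i)$. So at most $C\ell$ of these sets cover the path.

Let $R$ be the restriction of $\Pi_x$ to the product of the continua $X=\bigcup X_i$ and $Y=\bigcup Y_i$. By \eqref{rebase}, $R$ can be reparametrized as a rectangle based at $y_i$ whose first side contains the disc $\Pi_x(X_i,b_i)$. This does not change $n_s$ or $n_u$. Proposition \ref{discO} therefore gives $\diam f^{-n}R(X_i,b)\le C$ for all $i$, all $b\in Y$ and $n=\lceil\theta n_s(R)\rceil$. Sum over $i$, apply \eqref{level}, and argue in the same way for $f^{-1}$:
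\[
n_u(R)\le\theta\,n_s(R)+C\log\ell,\qquad n_s(R)\le\tau\,n_u(R)+C\log\ell .
\]
As $\theta\tau<1$, both numbers are at most $C\log\ell$, and so $U(R)+S(R)\le\ell^{C}$. The points $\tilde x,\tilde y,\tilde z$ lie in $X\times Y$, and lifted leaves project isometrically. Hence $d^u(\tilde x,\tilde z)+d^s(\tilde y,\tilde z)\le\ell^C$.
\end{proof}

Propositions \ref{gps} and \ref{poly}, together with Theorem \ref{ham}, prove Theorem \ref{precise}(2).

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{cond} we have $q_sq_u\le16\kappa_s\kappa_u/(\chi_s\chi_u)\le2/5$. Replacing $f$ by $f^{-1}$ if necessary, assume $q_s\le q_u$, so that $q_s<1$. Then
\[
\theta_u\theta_s\le\theta_u\hat\theta_s\le q_uq_s(2+q_s/2)<1,
\]
and both parts of Theorem \ref{precise} apply.
\end{proof}

\section{Proof of Corollary \ref{flat}}

Suppose $\kappa_u=0$. By Theorem \ref{main}, $f$ is conjugate to a hyperbolic affine automorphism of an infra-nilmanifold modelled on a simply connected nilpotent group $\mathcal N$. We must show that the unstable eigenvalues have equal moduli and that $\mathcal N$ is abelian. For this purpose we may pass to an iterate and assume that $f$ has a fixed point $x$. The affine map then lifts to a hyperbolic automorphism $\Phi$ of $\mathcal N$, with the identity lying over the point corresponding to $x$. We also write $\Phi$ for the induced automorphism of the Lie algebra $\mathfrak n$.

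Let $\mathcal N^u=\exp\mathfrak n^u$ be the unstable subgroup, with a left-invariant metric. The conjugacy restricts to a homeomorphism $\phi:\mathcal N^u\to W^u(x)$ with $\phi\circ\Phi=f\circ\phi$. Both $\phi$ and $\phi^{-1}$ are uniformly continuous for the leafwise distances. Since the leaves are length spaces, both maps send sets of a given diameter to sets of uniformly bounded diameter. Let $\ell_1\le\dots\le\ell_k$ be the logarithms of the moduli of the eigenvalues of $\Phi$ on $\mathfrak n^u$.

\begin{lemma}
We have $\ell_1=\dots=\ell_k$.
\end{lemma}

\begin{proof}
Let $\eta$ be a compactly supported $C^1$ function on $W^u(x)$ which equals $1$ near $x$, and put $\eta_n=\eta\circ f^{-n}$. A change of variables gives
\[
\int|\nabla\eta_n|^k\le C\max_y K^u(n,y)^{k-1}=e^{o(n)} .
\]
For $g\in\mathcal N^u$ let $w_n(g)$ be the mean of $\eta_n$ on $B^u(\phi(g),1)$, and let
\[
\omega_n(g)=\sup\{|w_n(g\exp\zeta)-w_n(g)|:\zeta\in\mathfrak n^u,\ |\zeta|\le1\}.
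\]
The Poincar\'e inequality, applied in a bounded number of overlapping charts, gives $\omega_n(g)^k\le C\int_{B^u(\phi(g),C)}|\nabla\eta_n|^k$. We integrate with respect to Haar measure. By Fubini's theorem, $\int\omega_n^k\le C\int|\nabla\eta_n|^k\le e^{o(n)}$.

Choose $\xi\in\mathfrak n^u$ with $|\Phi^n\xi|=e^{\ell_1n+o(n)}$, so long that $\phi(\exp\xi)$ is outside the support of $\eta$. There is a compact neighbourhood $V$ of the identity such that $w_n(g)=1$ and $w_n(g\exp\Phi^n\xi)=0$ for all large $n$ and all $g\in\Phi^nV$. With $T_n=\lceil|\Phi^n\xi|\rceil$, H\"older's inequality gives
\[
1\le T_n^{k-1}\sum_{i=0}^{T_n-1}\omega_n\big(g\exp(i\,\Phi^n\xi/T_n)\big)^k\qquad\text{for }g\in\Phi^nV .
\]
Haar measure on $\mathcal N^u$ is bi-invariant, so integration over $\Phi^nV$ yields
\[
e^{n(\ell_1+\dots+\ell_k)}\vol V\le T_n^k\int\omega_n^k\le e^{k\ell_1n+o(n)} .
\]
Thus $\ell_1+\dots+\ell_k\le k\ell_1$.
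\end{proof}

Suppose now that $\mathfrak n$ is not abelian. Then $\Phi$ induces a hyperbolic automorphism of the nonzero space $[\mathfrak n,\mathfrak n]/[\mathfrak n,[\mathfrak n,\mathfrak n]]$. This automorphism preserves a lattice, so it has an expanding eigenvalue, whose modulus must be $e^{\ell_1}$. On the other hand, this eigenvalue is a product of two eigenvalues of $\Phi$. Each factor has modulus $e^{\ell_1}$ or modulus less than $1$, so the product has modulus $e^{2\ell_1}$ or modulus less than $e^{\ell_1}$. This contradiction shows that $\mathcal N$ is abelian, and proves the first assertion of the corollary.

Uniformly $u$-quasiconformal maps clearly have $\kappa_u=0$. For the last assertion we use a theorem of Kalinin \cite[Theorem 1.3]{kal11}. It implies that a H\"older matrix cocycle over an Anosov diffeomorphism, whose return maps at periodic points have only eigenvalues of modulus one, grows subexponentially together with its inverse, uniformly on $M$. Choose a H\"older bundle $F$ with $E^u\oplus F$ trivial. Since $f^*E^u\cong E^u$, we have $f^*F\cong F$ after adding a trivial summand to $F$, so $F$ has a H\"older isometric automorphism covering $f$. We apply Kalinin's theorem to the direct sum of this automorphism and $|\det(Df|_{E^u})|^{-1/k}Df|_{E^u}$. This gives $\kappa_u=0$ and completes the proof of Corollary \ref{flat}.

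\end{document}
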